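# Multilinear compensated compactness along curved foliations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the product of $N$ weakly convergent sequences, each regular along the leaves of its own foliation, converges to the product of the weak limits. For real analytic, pairwise transversal foliations of codimension one, this holds if and only if there is no abelian relation. For foliations of class $C^2$, the joint Young measure is a product measure outside a resonant set. The case $N=3$ goes back to Joly, Métivier and Rauch; here $N$ is arbitrary. As a consequence we obtain closed equations for the Young measures of non-resonant semilinear hyperbolic systems of any size.

## 1. Introduction

This paper concerns weak limits of products of waves that oscillate across different foliations. Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$. The leaves of the $j$-th foliation are the level sets of a function $\varphi_j$. We call $\varphi=(\varphi_1,\dots,\varphi_N)$ a *web* if it satisfies the following

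**Assumption 1.**

- (A1) $\varphi_j\in C^2(\Omega)$, and $\nabla\varphi_j$ vanishes nowhere.
- (A2) For $i\ne j$, the vectors $\nabla\varphi_i$ and $\nabla\varphi_j$ are linearly independent everywhere.

We consider sequences $u^k=(u^k_1,\dots,u^k_N)$ such that

$$u_j^k\ \text{ and }\ X\cdot\nabla u_j^k\ \text{ are bounded in }L^1_{\rm loc}(\Omega)\quad\text{for every }C^1\text{ field }X\perp\nabla\varphi_j. \tag{1}$$

Examples are $u_j^k=f_j^k(\varphi_j)$ with bounded $f_j^k$, and bounded solutions of semilinear hyperbolic systems in one space dimension. For uniformly bounded sequences, the question is whether

$$u_j^k\rightharpoonup u_j\ \text{ for all }j\qquad\Longrightarrow\qquad u_1^k\cdots u_N^k\rightharpoonup u_1\cdots u_N . \tag{2}$$

For $N=2$ this is a form of the div-curl lemma of Murat and Tartar [T]. For $N\ge3$ there is an obstruction. An *abelian relation* is an identity

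$$g_1(\varphi_1)+\dots+g_N(\varphi_N)=0\quad\text{on a ball in }\Omega, \tag{3}$$

where the $g_j$ are smooth and the terms are not all constant. The waves $e^{\mathrm ikg_j(\varphi_j)}$ then have product one, and (2) fails.

Joly, Métivier and Rauch [JMR2] proved (2) for three smooth foliations of the plane under a non-resonance condition. Christ [C2] treated four analytic foliations without abelian relations, under auxiliary hypotheses. As far as we know, it has remained open for every $N\ge4$ whether (3) is the only obstruction. We show that it is.

The statement involves two weaker versions of (3). For Borel functions $\omega_1,\dots,\omega_N:\mathbb R\to\mathbb R$ put

$$Z(\omega):=\Big\{x\in\Omega:\ \sum_j\omega_j(\varphi_j(x))\nabla\varphi_j(x)=0,\ \text{ and }\omega_j(\varphi_j(x))\ne0\text{ for some }j\Big\}.$$

Among the countable unions of such sets, choose one of maximal Gaussian measure. It contains every $Z(\omega)$ up to a null set.

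**Definition 1.** This union is the *resonant part* $Z_\varphi$ of $\Omega$. Its complement $K_\varphi:=\Omega\setminus Z_\varphi$ is the *non-resonant part*. A point $x_0$ is *formally resonant* if for every $m$ there are polynomials $g_j$, with $g_j'(\varphi_j(x_0))$ not all zero, such that

$$\sum_jg_j(\varphi_j(x))=O(|x-x_0|^{m+1}). \tag{4}$$

**Theorem 1.** *Let $\varphi$ be a web with any number $N$ of members.*

*(a) Let $u^k$ satisfy (1) and generate the Young measure $\nu_x$, with marginals $\nu_{j,x}$. Then*
$$\nu_x=\nu_{1,x}\otimes\dots\otimes\nu_{N,x}\qquad\text{for a.e. }x\in K_\varphi .$$
*In particular, (2) holds on $K_\varphi$ for uniformly bounded sequences.*

*(b) If $\varphi$ is smooth, then almost every point of $Z_\varphi$ is formally resonant.*

*(c) If $\varphi$ is real analytic, the following are equivalent:*

- *(i) there is no abelian relation;*
- *(ii) $Z_\varphi$ is a null set;*
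- *(iii) (2) holds on $\Omega$ for all uniformly bounded sequences satisfying (1).*

**Remark 1.** (1) Let $n=2$ and $N\ge2$. Then (2) holds on $K_\varphi$ as soon as the bounds in (1) hold in $L^p_{\rm loc}$ for some $p>N/2$. Indeed, integration along the leaves gives locally $|u_j^k|\le F_j^k(\varphi_j)$ with $F_j^k$ bounded in $L^p$. By Hölder's inequality and Lemma 1 below, with indices taken modulo $N$,
$$\int\prod_j|u_j^k|^{2p/N}\le\prod_j\Big(\int F^k_j(\varphi_j)^pF^k_{j+1}(\varphi_{j+1})^p\Big)^{1/N}\le C .$$
The products are thus equi-integrable, and (a) identifies their limit.

(2) Theorem 1 is qualitative. It does not give the power rates of convergence obtained in [C1, C2] for $N\le4$, and it does not describe the limit on $Z_\varphi$.

One step of the proof resembles an argument of Neukamm and Olbermann [NO, Section 3] in the homogenization of plates. The curvature of a developable surface is constant along the rulings, up to a Jacobian. It can therefore interact with a Fourier mode of a periodic material only where the frequency of that mode is normal to the rulings. There are countably many modes, so all interaction is confined to countably many measurable sets, on each of which an exact relation holds.

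Here the product $u_2^k\cdots u_N^k$ is the analogue of the periodic material. This product has no lattice of frequencies, so countability needs a different source. We obtain it by induction on $N$. The theorem for $N-1$ factors shows that the spectral measure of the product is a convolution. Such a convolution charges the normal line of the first foliation only at sums of atoms. A cubic estimate then lets us sum over all scales of oscillation.

This leads to the sets $Z(\omega)$, the counterpart of the cylindrical part in [NO]. They may be nowhere dense, and the functions $\omega_j$ are only measurable. Parts (b) and (c) therefore require a regularity theorem, which we prove by an iteration at density points.

Earlier work falls into two groups. In harmonic analysis, (2) is the qualitative form of a smoothing inequality. An early instance is due to Bourgain [B]. Such inequalities hold for any number of factors when $\varphi_j=x_1+P_j(x_2)$ with polynomials of distinct degrees [KMPW], where translation invariance is available. Christ treats analytic webs without symmetry for $N=3$ in [C1], and for $N=4$ in [C2, C3]. His argument for four factors also uses the result for three, and it reduces the problem to approximate solutions of the equation that defines $Z(\omega)$. In nonlinear geometric optics, large systems have been treated for data with prescribed phases [JMR1] and for quadratic interactions [MS].

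Subsections 1.1 and 1.2 discuss the hypothesis and an application. Section 2 collects the tools. Section 3 treats a single scale of oscillation, and Section 4 completes the proofs.

### 1.1. Testing for resonance

For fixed $m$, condition (4) is a linear system determined by the $m$-jet of $\varphi$ at $x_0$. Parts (a) and (b) thus give a computable sufficient condition for (2).

This condition holds generically. Let $\varphi$ be smooth and choose $m$ with $\binom{m+n}{n}>n+N(m+1)$. We claim that for almost every tuple $p$ of polynomials of degree at most $m$, the map $\varphi+p$ has no formally resonant point in the open set where it is a web.

At such a point $x_0$ we can solve (4) for one member. So for some $i$, the $m$-jet of $\varphi_i+p_i$ at $x_0$ equals that of $h\big(\sum_{j\ne i}g_j(\varphi_j+p_j)\big)$, with polynomials $h,g_j$ of degree at most $m$. For fixed $p_j$, $j\ne i$, this expresses $p_i$ as a smooth function of $n+N(m+1)$ parameters. Hence $p_i$ lies in a null set, and Fubini's theorem proves the claim.

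For analytic planar webs with straight leaves, the answer is explicit. By Abel's theorem and its converse [PP, Chapters 3 and 4], an abelian relation exists exactly when, for some $d\ge3$, the leaves of $d$ of the foliations near some point lie on an algebraic curve of degree $d$ in the dual plane.

### 1.2. Relation to semilinear hyperbolic systems

On $\Omega=(0,T)\times\mathbb R$ consider

$$(\partial_t+c_j(t,x)\partial_x)u_j=b_j(t,x,u),\qquad j=1,\dots,N. \tag{5}$$

We assume that the speeds $c_j\in C^2(\overline\Omega)$ are pairwise distinct at each point and are bounded together with their derivatives. We take the $b_j$ bounded and Lipschitz. Let $\varphi_j(t,x)$ be the point at which the $j$-th characteristic through $(t,x)$ meets $\{t=0\}$. Then $\varphi$ is a web.

**Corollary 1.** *Suppose that $Z_\varphi$ is a null set. Let $u^k$ solve (5) with uniformly bounded initial data whose $j$-th component generates the Young measure $\nu_j^0$. Then the whole sequence $u^k$ generates $\nu_1\otimes\dots\otimes\nu_N$, where $(\nu_j)$ is the unique solution with uniformly bounded supports of*

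$$(\partial_t+c_j\partial_x)\nu_j+\partial_{v_j}(\bar b_j\nu_j)=0,\qquad \bar b_j:=\int b_j(t,x,v)\prod_{i\ne j}d\nu_i(v_i),\qquad \nu_j|_{t=0}=\nu_j^0 . \tag{6}$$

Nothing is assumed about the phases or scales of the initial oscillations. This extends the results of [MPT] for $N=2$, and of [JMR2] for non-resonant systems with $N=3$. For analytic speeds the hypothesis is necessary, already when $b=0$.

## 2. Notation and preliminaries

We use the following conventions.

- $B_r$ is the ball of radius $r$ about the origin, and $|A|$ is the Lebesgue measure of $A$.
- Functions are real valued unless stated otherwise.
- For locally bounded sequences, $\rightharpoonup$ denotes local weak\* convergence in $L^\infty$.
- $Y_i:=\nabla\varphi_i/|\nabla\varphi_i|^2$.
- For $j\neq i$ we set $Y_{ij}:=\pi/|\pi|^2$, where $\pi$ is the component of $\nabla\varphi_i$ orthogonal to $\nabla\varphi_j$.

These fields are as regular as $\nabla\varphi$, and

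$$Y_i\cdot\nabla\varphi_i=1,\qquad Y_{ij}\cdot\nabla\varphi_i=1,\qquad Y_{ij}\cdot\nabla\varphi_j=0. \tag{7}$$

### 2.1. Properties of webs

**Lemma 1.** *Let $B\Subset\Omega$ be a ball. The images of Lebesgue measure on $B$ under $\varphi_i$, and under $(\varphi_i,\varphi_j)$ for $i\ne j$, have bounded densities. In particular, $\varphi_i$ pulls back null sets to null sets, and composition with $\varphi_i$ preserves weak\* convergence. For distinct $i,j,l$,*

$$\int_B|h_1(\varphi_i)h_2(\varphi_j)h_3(\varphi_l)|\,dx\le C\|h_1\|_{L^2}\|h_2\|_{L^2}\|h_3\|_{L^2}. \tag{8}$$

*Proof.* By Assumption 1, both maps can be completed locally to coordinate systems. This gives the bounded densities. For (8), apply the Cauchy–Schwarz inequality to $h_1(\varphi_i)h_2(\varphi_j)$ and $h_3(\varphi_l)$. ∎

For part (b) we also need averages over small pieces of leaves. Suppose that $\varphi$ is smooth, $N\ge2$, $\varphi(0)=0$, and $|\nabla\varphi_j|\le1$ near $0$. Fix $\zeta\in C_c^\infty(B_1)$ with $\zeta\ge0$ and $\zeta=1$ on $B_{1/2}$. Let $\langle b\rangle_{i,r}(t)$ be the mean of $b$ on $\{\varphi_i=t\}$ with respect to the measure $\zeta(x/r)|\nabla\varphi_i|^{-1}d\mathcal H^{n-1}$. For fixed $m$ write

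$$\|b\|_r:=\max_{0\le l\le m+1}r^l\sup_{B_r}|D^lb| .$$

**Lemma 2.** *There are $c,C>0$ such that the following holds for all small $r$. If $j\ne i$, $b$ is smooth and $h$ is a bounded Borel function, then*

$$r^l\big|\partial_t^l\langle b\,h(\varphi_j)\rangle_{i,r}(t)\big|\le C\|b\|_r\,\frac1r\int_{-r}^r|h|\qquad\text{for }|t|<cr,\ \ 0\le l\le m+1. \tag{9}$$

*For Borel sets $A\subset\mathbb R^n$ and $A'\subset\mathbb R$,*

$$\frac1r\int_{-cr}^{cr}\langle 1_A\rangle_{i,r}\,dt\le C\,\frac{|A\cap B_r|}{|B_r|},\qquad\frac{|B_r\cap\varphi_j^{-1}(A')|}{|B_r|}\le C\,\frac{|A'\cap(-r,r)|}r. \tag{10}$$

*Proof.* Replacing $\varphi$ by $\varphi(r\,\cdot)/r$ reduces the claims to radius one. These rescaled webs converge in $C^\infty(\overline B_1)$ to a linear web. So for small $r$, the pair $(\varphi_i,\varphi_j)$ and $n-2$ fixed linear forms give coordinates $(t,s,z)$ near $\overline B_1$, with bounds independent of $r$.

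In these coordinates the mean in (9) is a quotient. Its numerator is $\iint\tilde b(t,s,z)h(s)\,ds\,dz$, where $\tilde b$ is $b\zeta$ times a Jacobian. Its denominator is smooth in $t$ and bounded below for $|t|<c$. Differentiation under the integral gives (9), and Fubini's theorem gives (10). ∎

### 2.2. Spectral measures

Let $\varepsilon_k\to0$ and let $U\subset\mathbb R^d$ be open. We call a sequence $v^k:U\to\mathbb R$ *admissible* if $|v^k|+\varepsilon_k|\nabla v^k|$ is locally bounded, uniformly in $k$.

**Definition 2.** A measurable family $(\sigma_x)_{x\in U}$ of finite nonnegative measures on $\mathbb R^d$ is the *spectral measure* of $v^k$ if

$$v^k(x+\varepsilon_ky)\,v^k(x)\rightharpoonup\int e^{\mathrm i\xi\cdot y}\,d\sigma_x(\xi)\qquad\text{for every }y\in\mathbb R^d .$$

This is the semiclassical measure of Gérard [G] and Lions and Paul [LP]. It is analogous to the two-scale limit used in [NO]. The next lemma is standard.

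**Lemma 3.** *Every admissible sequence has a subsequence with a spectral measure. If admissible sequences $v^k,w^k$ have spectral measures $\sigma_x,\tau_x$ that are mutually singular for a.e. $x$ in a measurable set $A$, then $v^kw^k\rightharpoonup0$ on $A$.*

*Proof.* Put $V^k=(v^k,w^k)$. The matrices $V^k(x+\varepsilon_ky)\otimes V^k(x)$ are Lipschitz in $y$, uniformly in $k$ and locally uniformly in $x$. Along a subsequence they converge weakly for each $y$, to a limit $\Gamma(x,y)$ that is measurable in $x$ and continuous in $y$.

For finitely many $y_a\in\mathbb R^d$ and $z_a\in\mathbb C^2$,
$$0\le\Big|\sum_az_a\cdot V^k(x+\varepsilon_ky_a)\Big|^2\rightharpoonup\sum_{a,b}z_a\cdot\Gamma(x,y_a-y_b)\bar z_b .$$
Taking rational $y_a,z_a$ shows that $\Gamma(x,\cdot)$ is positive definite for a.e. $x$. By Bochner's theorem it is the Fourier transform of a measure $M_x$ with values in the nonnegative Hermitian matrices. The diagonal entries of $M_x$ are the spectral measures.

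Moreover, $|M^{12}_x(S)|^2\le\sigma_x(S)\tau_x(S)$ for all Borel sets $S$. If $\sigma_x\perp\tau_x$, it follows that $\Gamma^{12}(x,0)=0$. So every weak limit point of $v^kw^k$ vanishes on $A$. ∎

## 3. Oscillations on a single scale

We say that a web has *property* (W) if, whenever $f_j^k\rightharpoonup f_j$ boundedly in $L^\infty(\mathbb R)$,

$$\prod_jf_j^k(\varphi_j)\rightharpoonup\prod_jf_j(\varphi_j)\qquad\text{on }K_\varphi. \tag{W}$$

If members of a web are deleted, the resonant part can only shrink, up to null sets. Property (W) for a subweb therefore gives convergence on $K_\varphi$.

This section deals with the following situation.

**(SS)** $N\ge2$, and all subwebs with $N-1$ members have property (W). Moreover $\varepsilon_k\to0$, and the functions $f_j^k:\mathbb R\to\mathbb R$ satisfy
$$|f_j^k|+\varepsilon_k|(f_j^k)'|\le C,\qquad f_1^k=\varepsilon_k(F^k)'\ \text{ with }|F^k|\le C .$$

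Thus no factor varies on a scale finer than $\varepsilon_k$, and the first factor averages to zero on coarser scales.

**Proposition 1.** *Under (SS) we have $\prod_jf_j^k(\varphi_j)\rightharpoonup0$ on $K_\varphi$.*

It suffices to prove this along a subsequence of any given subsequence. By Lemma 3 we may then assume that each $f_j^k$ has a spectral measure $(\sigma_{j,t})_{t\in\mathbb R}$. We may also assume that the admissible sequences

$$v^k:=f_1^k(\varphi_1),\qquad w^k:=\prod_{j\ge2}f_j^k(\varphi_j)$$

have spectral measures $\sigma_x$ and $\tau_x$. We use two lemmas, which are proved after the proposition.

**Lemma 4.** *For a.e. $x\in K_\varphi$:*

*(a) $\sigma_x$ is the image of $\sigma_{1,\varphi_1(x)}$ under $\xi_1\mapsto\xi_1\nabla\varphi_1(x)$, and $\sigma_x(\{0\})=0$.*

*(b) $\tau_x$ is the image of $\bigotimes_{j\ge2}\sigma_{j,\varphi_j(x)}$ under $(\xi_2,\dots,\xi_N)\mapsto\sum_{j\ge2}\xi_j\nabla\varphi_j(x)$.*

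**Lemma 5.** *For each $j$ there are countably many Borel functions $\omega_j^q:\mathbb R\to\mathbb R$ such that, for a.e. $t$, every atom of $\sigma_{j,t}$ is one of the numbers $\omega_j^q(t)$.*

*Proof of Proposition 1.*

**Step 1. Only countably many frequencies are normal to the first foliation.** Fix $x$ as in Lemma 4. The measure $\sigma_x$ is carried by the line $L_x:=\mathbb R\nabla\varphi_1(x)$. Consider the countable set

$$S_x:=\Big\{\sum_{j\ge2}\xi_j\nabla\varphi_j(x):\ \text{each }\xi_j\text{ is an atom of }\sigma_{j,\varphi_j(x)}\Big\}.$$

Fix $j\ge2$ and all $\xi_l$ with $l\ne j$. By (A2), at most one value of $\xi_j$ places $\sum_{l\ge2}\xi_l\nabla\varphi_l(x)$ on $L_x$. By Fubini's theorem, the tuples that are mapped to $L_x$ and for which $\xi_j$ is not an atom have product measure zero. Lemma 4(b) therefore gives

$$\tau_x(L_x\setminus S_x)=0. \tag{11}$$

**Step 2. These frequencies lead to resonance.** Suppose that $\sigma_x(S_x)>0$. Then some point of $S_x$ is an atom of $\sigma_x$. By Lemma 4(a), there are atoms $\xi_j$ of $\sigma_{j,\varphi_j(x)}$ with

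$$\xi_1\nabla\varphi_1(x)=\sum_{j\ge2}\xi_j\nabla\varphi_j(x),\qquad\xi_1\ne0 .$$

By Lemmas 1 and 5, almost every such $x$ belongs to one of the countably many sets $Z(-\omega_1^{q_1},\omega_2^{q_2},\dots,\omega_N^{q_N})$. Each of these meets $K_\varphi$ in a null set.

Hence $\sigma_x(S_x)=0$ for a.e. $x\in K_\varphi$. With (11) this shows $\sigma_x\perp\tau_x$, and Lemma 3 completes the proof. ∎

*Proof of Lemma 4.* Put $\gamma_j^k(t,s):=f_j^k(t+\varepsilon_ks)f_j^k(t)$. These functions are uniformly bounded and uniformly Lipschitz in $s$. For each $s$,
$$\gamma_j^k(t,s)\rightharpoonup\gamma_j(t,s):=\int e^{\mathrm i\xi s}\,d\sigma_{j,t}(\xi).$$

Fix $y\in\mathbb R^n$. Taylor expansion of the $\varphi_j$ gives, locally uniformly,
$$w^k(x+\varepsilon_ky)\,w^k(x)=\prod_{j\ge2}\gamma_j^k\big(\varphi_j(x),\nabla\varphi_j(x)\cdot y\big)+o(1).$$

On a compact set, replace each $\nabla\varphi_j\cdot y$ by a step function $s_j$ at distance at most $\delta$. This changes the product by $O(\delta)$, uniformly in $k$. On each set where all the $s_j$ are constant, apply property (W) of $(\varphi_2,\dots,\varphi_N)$ to the sequences $\gamma_j^k(\cdot,s_j)$. Letting $\delta\to0$, we find

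$$\int e^{\mathrm i\xi\cdot y}\,d\tau_x(\xi)=\prod_{j\ge2}\gamma_j\big(\varphi_j(x),\nabla\varphi_j(x)\cdot y\big)\qquad\text{for a.e. }x\in K_\varphi .$$

Both sides are continuous in $y$, so the exceptional set can be chosen independently of $y$. This proves (b).

The same argument with one factor, using Lemma 1, proves the first claim in (a). For the second, (SS) gives
$$\int_{-R}^R\gamma_1^k(t,s)\,ds=f_1^k(t)\big(F^k(t+\varepsilon_kR)-F^k(t-\varepsilon_kR)\big),$$
which is bounded independently of $k$ and $R$. Thus, for a.e. $t$,
$$\sigma_{1,t}(\{0\})=\lim_{R\to\infty}\frac1{2R}\int_{-R}^R\gamma_1(t,s)\,ds=0. \qquad ∎$$

*Proof of Lemma 5.* Choose a Borel version of $t\mapsto\sigma_{j,t}$. For rational $q>0$ take the quantile
$$\omega_j^q(t):=\inf\{\xi:\ \sigma_{j,t}((-\infty,\xi])\ge q\},$$
and replace it by $0$ where it is infinite. At each atom the distribution function jumps over some rational $q$. ∎

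## 4. Proof of Theorem 1

### 4.1. Proof of Theorem 1 (a) – factorization

Fix a ball $B\Subset\Omega$ and a bounded interval containing all the sets $\varphi_j(B)$. Let $\mathcal F$ be the class of tuples $f=(f_1,\dots,f_N)$ that vanish outside this interval and satisfy $|f_j|\le1$.

Choose a real, even Schwartz function $\chi$ such that $\hat\chi$ has compact support and equals one near $0$. Define $\psi$ by $\hat\psi(\xi)=-\hat\chi'(\xi)/\xi$. With $\chi_r=r^{-1}\chi(\cdot/r)$, and $\psi_r$ defined likewise, set

$$f_{j,r}:=f_j*\chi_r,\qquad g_{j,r}:=f_j*\psi_r .$$

Then $r\partial_rf_{j,r}=r^2g_{j,r}''$. For each $l$, the functions $r^lf_{j,r}^{(l)}$ and $r^lg_{j,r}^{(l)}$ are bounded uniformly in $r$ and $f\in\mathcal F$. By Plancherel's theorem,

$$\int_0^\infty e_f(r)^2\,\frac{dr}r\le C,\qquad\text{where }\ e_f(r)^2:=\sum_j\big(\|g_{j,r}\|_{L^2}^2+\|rf_{j,r}'\|_{L^2}^2\big). \tag{12}$$

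For $\eta\in C_c^\infty(B)$ with $|\eta|\le1$ put

$$I_f(r):=\int\eta\prod_jf_{j,r}(\varphi_j)\,dx,\qquad f_{j,0}:=f_j .$$

By Lemma 1, $I_f$ is continuous at $r=0$. The following estimate is proved at the end of this subsection.

**Lemma 6.** *For $f\in\mathcal F$ we have $|rI_f'(r)|\le C_\eta r+Ce_f(r)^3$, with $C$ independent of $\eta$.*

The exponent here is larger than the one in (12). Scales that carry little energy are therefore negligible, however many there are.

*Proof of statement (a).*

**Step 1. Every web has property (W).** We use induction on $N$. The case $N=1$ is contained in Lemma 1. For $N\ge2$ we have

$$rI_f'(r)=\sum_i\int\eta\;r^2g_{i,r}''(\varphi_i)\prod_{j\ne i}f_{j,r}(\varphi_j)\,dx. \tag{13}$$

Take any $r_k\to0$ and $f^k\in\mathcal F$. After relabelling, the factors in each term of (13) satisfy (SS) with $\varepsilon_k=r_k$. Proposition 1 yields

$$\beta:=\limsup_{r\to0}\ \sup_{f\in\mathcal F}|rI_f'(r)|\le C\int_{Z_\varphi}|\eta|\,dx .$$

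Let $\beta'>\beta$. For small $r$ and all $f\in\mathcal F$, Lemma 6 gives
$$|rI_f'(r)|\le C_\eta r+\min\{\beta',Ce_f(r)^3\}\le C_\eta r+C(\beta')^{1/3}e_f(r)^2 .$$
Integrating against $dr/r$ and using (12), we obtain

$$\limsup_{\rho\to0}\ \sup_{f\in\mathcal F}|I_f(0)-I_f(\rho)|\le C\Big(\int_{Z_\varphi}|\eta|\,dx\Big)^{1/3}. \tag{14}$$

Now let $f^k\rightharpoonup f$. To prove (W) on $B$ we may assume $f^k,f\in\mathcal F$. For fixed $\rho>0$ we have $f_{j,\rho}^k\to f_{j,\rho}$ pointwise and boundedly, so $I_{f^k}(\rho)\to I_f(\rho)$. Let $D$ be a weak limit point of $\prod_jf_j^k(\varphi_j)-\prod_jf_j(\varphi_j)$. By (14),

$$\Big|\int\eta D\,dx\Big|\le C\Big(\int_{Z_\varphi}|\eta|\,dx\Big)^{1/3}.$$

The constant does not depend on $\eta$. By approximation we may take $\eta=1_{B\cap K_\varphi}\operatorname{sign}D$. Hence $D=0$ on $B\cap K_\varphi$.

**Step 2. General sequences.** Take $B$ so small that, for each $j$, there are $C^2$ coordinates $(\varphi_j,z)$ near $\overline B$. Divide $z$-space into cubes of side $\delta$. Let $v_j^k$ be obtained from $u_j^k$ by averaging in $z$ over these cubes. By (1) and Poincaré's inequality,
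$$\|u_j^k-v_j^k\|_{L^1(B)}\le C\delta .$$

The ball splits into finitely many measurable sets, independent of $k$, on each of which every $v_j^k$ is a function of $\varphi_j$. Let $\Phi_1,\dots,\Phi_N$ be bounded and Lipschitz. Along a subsequence, Step 1 applies to the functions $\Phi_j(v_j^k)$ on each of these sets. It follows that

$$\int_{B\cap K_\varphi}\Big|\int\prod_j\Phi_j(v_j)\,d\nu_x(v)-\prod_j\int\Phi_j\,d\nu_{j,x}\Big|\,dx\le C\delta .$$

Let $\delta\to0$, and let the $\Phi_j$ run through a countable set that is dense in $C_0(\mathbb R)$. ∎

*Proof of Lemma 6.* Consider the $i$-th term in (13). By (7),
$$r^2g_{i,r}''(\varphi_i)=r\,Y_i\cdot\nabla\big[rg_{i,r}'(\varphi_i)\big].$$
Integrate by parts. The term in which the derivative falls on $\eta Y_i$ is at most $C_\eta r$. The others are, up to sign,

$$\int\eta\,(Y_i\cdot\nabla\varphi_j)\;rg_{i,r}'(\varphi_i)\;rf_{j,r}'(\varphi_j)\prod_{l\ne i,j}f_{l,r}(\varphi_l)\,dx,\qquad j\ne i .$$

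Here we write $rg_{i,r}'(\varphi_i)=r\,Y_{ij}\cdot\nabla[g_{i,r}(\varphi_i)]$ and integrate by parts again. The coefficients are of class $C^1$, so their derivatives contribute at most $C_\eta r$. The derivative of $f_{j,r}'(\varphi_j)$ along $Y_{ij}$ vanishes. Each remaining term is bounded by

$$C\int_B|g_{i,r}(\varphi_i)|\,|rf_{j,r}'(\varphi_j)|\,|rf_{l,r}'(\varphi_l)|\,dx$$

with distinct $i,j,l$. By (8), this is at most $Ce_f(r)^3$. ∎

### 4.2. Proof of Theorem 1 (b) & (c) – regularity of resonances

Regularity of measurable solutions of a functional equation is classically obtained by integrating the equation; see [J]. Our equation holds only on a set of positive measure. We therefore combine integration with an iteration of Campanato type, in which errors are measured outside small exceptional sets.

Let $\varphi$ be smooth and let $E=Z(\omega)$. By Lemma 1, almost every $x_0\in E$ is a density point of $E$ such that each $\omega_j$ is approximately continuous at $\varphi_j(x_0)$. Fix such a point. After translating and multiplying $\varphi$ by a constant, we may assume that $x_0=0$, $\varphi(0)=0$, and $|\nabla\varphi_j|\le1$ near $0$.

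Fix $m$. For a tuple $P=(P_1,\dots,P_N)$ of polynomials of degree at most $m$, let $|P|$ be the largest modulus of a coefficient, and set

$$F_P:=\sum_jP_j(\varphi_j)\nabla\varphi_j .$$

Given $\rho\in(0,1)$, put $\theta:=\rho^{m+1}$. We call $P$ an *$(r,M)$-approximation* if

$$\big|\{t\in(-r,r):\ |\omega_j(t)-P_j(t)|>M\}\big|\le\theta r\qquad\text{for all }j .$$

We state two lemmas, deduce the theorem, and then prove the lemmas.

**Lemma 7.** *There are $\rho,r_0\in(0,1)$ and $C$ with the following property. Let $r\le r_0$, let $P$ be an $(r,M)$-approximation, and put $\bar M:=M+r^{m+1}|P|$. Then*

$$\|F_P\|_r\le C\bar M, \tag{15}$$

*and there is a $\big(\rho r,\tfrac12\rho^{m+1/2}\bar M\big)$-approximation $\tilde P$ with $|\tilde P-P|\le C\bar Mr^{-m}$.*

**Lemma 8.** *A real analytic web with a formally resonant point has an abelian relation.*

*Proof of statement (b).* Since $Z_\varphi$ is a countable union of sets $Z(\omega)$, it suffices to show that the point $x_0=0$ fixed above is formally resonant.

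For large $M_0$, the tuple $P^0=0$ is an $(r_0,M_0)$-approximation. Lemma 7 produces $(r_k,M_k)$-approximations $P^k$ with $r_k=\rho^kr_0$. Put
$$A_k:=\max\{M_kr_k^{-m-1/2},\,|P^k|\}.$$
Then $\bar M_k\le2A_kr_k^{m+1/2}$, and so
$$M_{k+1}\le A_kr_{k+1}^{m+1/2},\qquad|P^{k+1}-P^k|\le CA_kr_k^{1/2}.$$
Thus $A_{k+1}\le(1+Cr_k^{1/2})A_k$. The sequence $A_k$ is therefore bounded, and $P^k$ converges to some $P$.

By (15), for $l\le m$,
$$|D^lF_{P^k}(0)|\le C\bar M_kr_k^{-l}\to0 .$$
Hence $F_P(x)=O(|x|^{m+1})$.

On at least half of $(-r_k,r_k)$ we have $|\omega_j-P_j^k|\le M_k$, and $M_k\to0$. Approximate continuity gives $P_j(0)=\omega_j(0)$. These numbers are not all zero, because $0\in E$. The polynomials $g_j(t):=\int_0^tP_j$ satisfy $\nabla\sum_jg_j(\varphi_j)=F_P$, and hence (4). ∎

*Proof of statement (c).* Statement (b) and Lemma 8 show that (i) implies (ii). Statement (a) shows that (ii) implies (iii).

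Finally, suppose that (3) holds. After shrinking the ball and relabelling, $g_1'(\varphi_1)$ vanishes nowhere on it. On this ball $e^{\mathrm ikg_1(\varphi_1)}\rightharpoonup0$, while $\prod_je^{\mathrm ikg_j(\varphi_j)}=1$. Extend the functions $e^{\mathrm ikg_j}$ by zero to $\mathbb R$ and pass to a weakly convergent subsequence. By multilinearity, (iii) would apply to these complex sequences. So (iii) fails. ∎

*Proof of Lemma 7.* The constants $C$ in this proof do not depend on $\rho$. We first choose $\rho$ small and then $r_0$ small.

**Step 1. Proof of (15).** Let $G$ be the set of $x\in E\cap B_r$ such that $|\omega_j-P_j|(\varphi_j(x))\le M$ for all $j$. Since $0$ is a density point of $E$, (10) gives
$$|B_r\setminus G|\le(C\theta+o(1))|B_r|\le\tfrac12|B_r| .$$
On $E$ we have

$$F_P=-\sum_j(\omega_j-P_j)(\varphi_j)\nabla\varphi_j, \tag{16}$$

so $|F_P|\le NM$ on $G$. Also $|D^{m+1}F_P|\le C|P|$ on $B_r$. The Taylor polynomial of $F_P$ of degree $m$ is thus bounded by $C\bar M$ on $G$.

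By the Remez inequality, a polynomial of degree at most $m$ that is bounded by one on half of $B_1$ has coefficients bounded in terms of $m$ and $n$. Rescaling and adding the Taylor remainder gives (15).

**Step 2. Averaging over leaves.** Let $h_j$ be $\omega_j-P_j$ truncated at $\pm M$. Fix $i$ and put

$$H:=-Y_i\cdot F_P-\sum_{j\ne i}(Y_i\cdot\nabla\varphi_j)\,h_j(\varphi_j),\qquad s:=\langle H\rangle_{i,r}.$$

By (15) and (9),

$$\sup_{B_r}|H|\le C\bar M,\qquad r^l|s^{(l)}(t)|\le C\bar M\quad\text{for }|t|<cr,\ \ l\le m+1. \tag{17}$$

Let $G_i$ be defined like $G$, but with no condition for the index $i$. By (16) and (7),

$$H=(\omega_i-P_i)(\varphi_i)\qquad\text{on }G_i. \tag{18}$$

Call $t\in(-cr,cr)$ *good* if $\langle1_{\Omega\setminus E}\rangle_{i,r}(t)\le\theta$. By (10), the remaining $t$ have measure at most
$$C\theta^{-1}r\,\frac{|B_r\setminus E|}{|B_r|}\le\theta\rho r,$$
provided $r_0$ is small.

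Let $t$ be good. For $j\neq i$, apply (9) with $b=1$, $l=0$, and $h$ the indicator function of $\{|\omega_j-P_j|>M\}$. This gives $\langle1_{B_r\setminus G_i}\rangle_{i,r}(t)\le C\theta<1$. By (18), on the leaf $\{\varphi_i=t\}$ the function $H$ equals the constant $\omega_i(t)-P_i(t)$, except on a set of relative weight at most $C\theta$. In particular this constant is bounded by $\sup_{B_r}|H|$. Therefore

$$|\omega_i(t)-P_i(t)-s(t)|\le C\theta\bar M\qquad\text{for every good }t. \tag{19}$$

**Step 3. The new approximation.** Take $\r\le c$. Let $\tilde P_i$ be $P_i$ plus the Taylor polynomial of $s$ of degree $m$ at $0$. By (17), $|\tilde P-P|\le C\bar Mr^{-m}$. For good $t$ with $|t|<\rho r$, estimates (17) and (19) give
$$|\omega_i(t)-\tilde P_i(t)|\le C\rho^{m+1}\bar M\le\tfrac12\rho^{m+1/2}\bar M$$
if $\rho$ is small. The exceptional set has measure at most $\theta\rho r$, as required. ∎

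*Proof of Lemma 8.* We use the classical reduction of (3) to an ordinary differential equation; compare [PP, Chapter 2]. Assume that the point is $0$ and that $\varphi(0)=0$.

For polynomials $g_j$ satisfying (4), record the vector of derivatives $g_j^{(l)}(0)$, where $1\le j\le N$ and $0\le l<N$. These vectors form a subspace $V_m\subset\mathbb R^{N^2}$. The subspaces decrease with $m$ and hence stabilize. So there is $y_0\in\bigcap_mV_m$ whose entries with $l=1$ are not all zero. For $m\ge N$, let $g^m$ be a solution of (4) that realizes $y_0$.

Evaluate the $N$-th derivative of $\sum_jg_j^m(\varphi_j)$ on the $N$ vectors $Y_i$ and $Y_{ij}$, $j\ne i$. By the chain rule and (7), the only $N$-th derivative of a $g_j^m$ that survives is the one with $j=i$. Hence

$$(g_i^m)^{(N)}(\varphi_i)=\sum_{j}\sum_{l<N}a_{ijl}\,(g_j^m)^{(l)}(\varphi_j)+O(|x|^{m+1-N}), \tag{20}$$

with analytic coefficients $a_{ijl}$ independent of $m$.

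Choose $e\in\mathbb R^n$ with $e\cdot\nabla\varphi_j(0)\ne0$ for all $j$. Put $y^m_{j,l}(s):=(g_j^m)^{(l)}(\varphi_j(se))$ for $l<N$. By (20),
$$(y^m)'=A(s)y^m+O(|s|^{m+1-N}),\qquad y^m(0)=y_0,$$
where $A$ is analytic and independent of $m$. The solution of $y'=Ay$ with $y(0)=y_0$ is analytic, and $y-y^m=O(|s|^{m+2-N})$ for every $m$.

Define analytic functions $g_j$ near $0$ by $g_j(\varphi_j(se))=y_{j,0}(s)$. Then $g_j-g_j^m=O(|t|^{m+2-N})$. It follows that the numbers $g_j'(0)$ are not all zero, and that $\sum_jg_j(\varphi_j)$ vanishes to infinite order at $0$. Being analytic, it vanishes on a ball. ∎

### 4.3. Proof of Corollary 1

The solutions $u^k$ are uniformly bounded and satisfy (1). By Theorem 1(a), the Young measure generated by any subsequence has the form $\nu_1\otimes\dots\otimes\nu_N$. For smooth $\Phi$,
$$(\partial_t+c_j\partial_x)\Phi(u_j^k)=\Phi'(u_j^k)\,b_j(t,x,u^k).$$
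Passing to the limit in the weak form of this equation, including the initial term, gives (6).

It remains to prove uniqueness. Along almost every $j$-th characteristic, (6) is a continuity equation in $v_j$ whose velocity $\bar b_j$ is bounded and Lipschitz in $v_j$. A probability-valued solution of such an equation is the image of its initial value under the flow [AGS, Section 8.1].

For two solutions $\nu,\nu'$, let $d(t)$ be the essential supremum over $x$, and the maximum over $j$, of the Wasserstein distance $W_1(\nu_j,\nu_j')$. Their velocities differ by at most $Cd(t)$. Their flows therefore differ by at most $C\int_0^td$. This gives $d(t)\le C\int_0^td$, and Gronwall's inequality yields $d=0$. ∎
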